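\documentclass[a4paper]{amsart}
\usepackage{amssymb}
\usepackage[T1]{fontenc}
\usepackage{enumerate}

\newcommand{\A}{\mathbb{A}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\weights}{\mathbf{P}}
\newcommand{\bra}{\langle}
\newcommand{\ket}{\rangle}
\DeclareMathOperator{\Sk}{Sk}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\SL}{SL}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title{Canonical bases for skein algebras of closed surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

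\begin{abstract}
We construct a canonical basis of the skein algebra of a closed surface of genus at least two, for every simply connected semisimple group $G$. The mapping class group permutes this basis up to signs. Setting $q=1$ gives a basis with the same property for the regular functions on the $G$-character variety. The key step is to pass to the limit $q\to0$ in the Plancherel formula for complex semisimple quantum groups.
\end{abstract}

\maketitle

\section{Introduction}

The Drinfeld double $G_q$ of a $q$-deformed compact semisimple Lie group is a quantum version of the associated complex group $G$. Its Plancherel formula was found by Buffenoir and Roche \cite{BR} for $G=\SL(2,\mathbb{C})$, and by Voigt and Yuncken \cite{VY} in general. One reason for studying this formula is the quantization of the moduli space of flat $G$-connections on a surface, see \cite{BNR}, \cite{GT}. The convolution algebra of $G_q$ is Morita equivalent to the skein category of the annulus, and so it acts whenever a surface is cut open along a curve.

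In this paper we use the Plancherel formula to construct canonical bases for these quantized moduli spaces. Let $G$ be a simply connected complex semisimple group and let $\Sigma$ be a closed oriented surface of genus at least two. The skein algebra $\Sk_\A(\Sigma)$ is defined over $\A=\Z[v,v^{-1}]$, where $v$ is a root of $q$. It carries a bar involution and a bilinear form with values in Laurent series, the Yang-Mills form. Our main result, Theorem \ref{main}, is that the solutions of
\[
x\in\Sk_\A(\Sigma),\qquad \overline{x}=x,\qquad \bra x,x\ket\in1+v\Z[[v]]
\]
form a basis of $\Sk_\A(\Sigma)$ up to signs. These conditions involve no choices, so the mapping class group acts on the basis by signed permutations. Every pants decomposition gives a parametrization of the basis by coordinates of Dehn-Thurston type. At $v=1$ we obtain a basis of the ring $\mathbb{C}[\Hom(\pi_1\Sigma,G)]^G$.

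For $G=\SL(2,\mathbb{C})$ it is classical that multicurves give a basis \cite{Prz}, and our construction recovers the band basis of \cite{Thu}. The search for an analogue for general $G$ goes back to Fock and Goncharov \cite{FG}. Before explaining our approach, let us recall the existing methods. If the surface has punctures, then ideal triangulations provide cluster coordinates, and one obtains bases of theta functions \cite{GHKK}, \cite{GS}, \cite{DM}. For groups of rank two, Sikora and Westbury \cite{SW} obtained bases of reduced webs from the confluent presentations of Kuperberg \cite{Kup}. A closed surface has no ideal triangulation, and comparable presentations are not available in higher rank. We know of no earlier basis for closed surfaces and simple groups of rank at least three which is preserved by the mapping class group.

Our proof starts with surfaces with boundary. For these, Lusztig's bases of invariant tensors give a basis of spin networks, and a triangular correction makes it independent of all choices. A closed surface is obtained by gluing pairs of pants, that is, by a tensor product over the convolution algebra of $G_q$. To control this tensor product we determine the canonical basis of the annulus in spectral terms. The unitary principal series of $G_q$ is parametrized by a weight $\mu$ and a point of a compact torus. As $q\to0$, the Plancherel density on the component $\mu$ tends, after rescaling, to the Weyl density of the Levi subgroup which centralizes $\mu$. We deduce that the canonical basis of the annulus tends to the basis formed by irreducible characters of Levi subgroups times matrix units. The weight $\mu$ then plays the role of an intersection number, and the character that of a twist coordinate. The growth of a basis element under Dehn twists allows us to turn these statements about $q=0$ into exact ones.

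Several ideas are taken from elsewhere. The characterization of a basis by integrality, bar invariance and almost orthonormality is due to Kashiwara and Lusztig \cite{Kas}, \cite{Lus}. The bilinear forms come from \cite{AGS} and \cite{BFK}, and in the physics literature they appear as Schur indices of line operators \cite{GT}. Our treatment of the annulus is modelled on Lusztig's asymptotic Hecke algebra \cite{LusCells}, which Guilhot and Parkinson \cite{GP} have related to leading terms of a Plancherel formula. We do not single out preferred signs, and we make no claim about positivity of structure constants or about the relation with theta functions.

The paper is organized as follows. Section \ref{secprelim} contains background on quantum groups and skein spaces, and Section \ref{secboundary} treats surfaces with boundary. In Section \ref{secannulus} we compute the limit of the Plancherel formula, and in Section \ref{secpants} we apply it to pairs of pants. The main theorem is proved in Section \ref{secmain}. Section \ref{secremarks} contains some complements, and Section \ref{seccharacter} deals with character varieties.

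We end with some notation. We write $\K=\Q(v)$ and $\F=\Z((v))$, and view both inside $\Q((v))$. The order of vanishing at $v=0$ is denoted by $\val$, and $a\equiv b$ means $\val(a-b)>0$. A family of vectors is \emph{almost orthonormal} if its scalar products lie in $\delta_{ij}+v\Z[[v]]$.

\section{Preliminaries}\label{secprelim}

In this section we fix our conventions and state the results on quantum groups and skein spaces which we need.

Let $\mathfrak{g}$ be the Lie algebra of $G$. We write $\weights\supset\weights^+$ for the weights and dominant weights, $W$ for the Weyl group, and $\rho$ for the half-sum of the positive roots. The invariant form is normalized so that short roots have square length $2$. Weights are ordered by dominance, and tuples of weights componentwise. Put $q=v^n$, where $n>0$ is an integer with $n(\weights,\weights)\subset\Z$.

We follow \cite{Lus}, with the parameter of that book equal to $q^{-1}$. Let $\C$ be the ribbon category of finite dimensional $U_q(\mathfrak{g})$-modules of type $1$ over $\K$. The simple module of highest weight $\lambda$ is $V_\lambda$, its weight spaces are $V_\lambda[\mu]$, and its dual has highest weight $\lambda^*$. Its quantum dimension $d_\lambda$ lies in $q^{-(2\rho,\lambda)}(1+v\Z[v])$. The contravariant form of \cite[19.1]{Lus} gives a scalar product on $V_\lambda$, and hence on tensor products and their duals. For real $v\in(0,1)$ this makes $\C$ a rigid $C^*$-tensor category.

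A \emph{lattice} is a free $\A$-form of an object of $\C$ which is stable under the integral modified algebra $\dot U_\A$. The Weyl lattice $\Delta_\lambda\subset V_\lambda$ is generated by the highest weight vector. A Weyl filtration is a finite filtration whose subquotients are Weyl lattices.

Twisting by the bar automorphism, which sends $v$ to $v^{-1}$, is a semilinear involution of $\C$. The quasi-$R$-matrix makes it monoidal. It preserves lattices, because the quasi-$R$-matrix is integral, and it preserves the pivotal structure, because $\overline{d_\lambda}=d_\lambda$. We identify $V_\lambda$ with its twist by fixing the highest weight vector.

\begin{theorem}[Kashiwara, Lusztig]\label{KL}
Let $M=\Delta_{\lambda_1}\otimes\cdots\otimes\Delta_{\lambda_m}$.
\begin{enumerate}[a)]
\item The canonical basis of $\Delta_\lambda$ is almost orthonormal. The projections onto the isotypical components for the $i$-th copy of $U_{q_i}(\mathfrak{sl}_2)$ are regular at $v=0$ in this basis. At $v=0$ they are the projections onto the $i$-strings of the corresponding length in the crystal.
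\item The lattice $M$ has a Weyl filtration.
\item The $\A$-module of invariant functionals $M\to\A$ has an almost orthonormal basis of bar invariant elements.
\end{enumerate}
\end{theorem}

See \cite{Kas} and \cite[Chapters 19, 20, 27]{Lus}. The basis in c) is dual to the canonical basis of the coinvariants of $M$. In the case $M=\Delta_{\lambda^*}\otimes\Delta_\lambda$ it has a single element $\cap_\lambda$, which we use to identify $V_{\lambda^*}$ with $V_\lambda^*$. Then $\Delta_{\lambda^*}$ is the submodule of $\Delta_\lambda^*$ generated by the functional dual to the highest weight vector. By a), these two lattices have the same $\F$-span.

We also need tilting lattices. They exist by \cite[Proposition 4.26]{Rou}, applied to the generalized $q$-Schur algebras over $\A$, see \cite{Dot}.

\begin{prop}\label{tilting}
For every $\lambda\in\weights^+$ there is a lattice $X_\lambda$ with highest weight $\lambda$, of multiplicity one, such that $X_\lambda/\Delta_\lambda$ and $X_\lambda^*/\Delta_{\lambda^*}$ have Weyl filtrations.
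\end{prop}

Note that an extension $0\to\A\to E\to\Delta_\lambda\to0$ of a Weyl lattice by the trivial one splits, since a lift of the highest weight vector to $E[\lambda]$ is again a highest weight vector. Thus an invariant functional on a sublattice extends whenever the quotient has a Weyl filtration.

Now let $S$ be a compact oriented surface with finitely many marked points on its boundary, each labelled by a dominant weight. A \emph{net} is a graph embedded in $S$, with edges labelled by objects of $\C$ and vertices by invariant functionals. At a marked point with label $\nu$, an edge labelled $V_\nu$ enters the surface. The skein space $\Sk(S)$ is the $\K$-span of all nets, modulo isotopy and the relations which hold in $\C$ inside a disc. A crossing can be viewed as a vertex, so this is the usual skein module of $S\times[0,1]$. Without marked points it is an algebra under stacking. We refer to \cite{Kir}, \cite{Coo} for these facts and the gluing rules below.

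A net is \emph{integral} if its edges are labelled by lattices, with $\Delta_\nu$ at a marked point with label $\nu$, and its vertices by $\A$-valued functionals. We write $\Sk_\A(S)\subset\Sk(S)$ for the $\A$-span of the integral nets. Applying the bar involution to all labels gives an involution of $\Sk(S)$ which preserves $\Sk_\A(S)$.

If $S$ is a disc with labels $\nu_1,\dots,\nu_m$, then $\Sk(S)=\Hom_\C(V_{\nu_1}\otimes\cdots\otimes V_{\nu_m},\K)$. In general, let $a=(a_1,\dots,a_k)$ be disjoint properly embedded arcs which avoid the marked points, and let $S_a$ be the cut surface. Then
\begin{equation}\label{cut}
\Sk(S)=\bigoplus_{\lambda\in(\weights^+)^k}\Sk(S_a;\lambda),
\end{equation}
where the two copies of $a_i$ receive marked points with labels $\lambda_i$ and $\lambda_i^*$. This decomposition commutes with the bar involution. We write $x_\lambda$ for the components of $x$, and call those $\lambda$ with $x_\lambda\neq0$ the \emph{labels of $x$} on $a$.

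Suppose that $S$ has no closed component. Then there is a unique way to extend the scalar products on the skein spaces of discs such that
\begin{equation}\label{cutform}
\bra x,y\ket=\sum_\lambda\prod_i\bra\cap_{\lambda_i},\cap_{\lambda_i}\ket^{-1}\,\bra x_\lambda,y_\lambda\ket
\end{equation}
for all systems of arcs, compare \cite{AGS}, \cite{BFK}. Indeed, the formula holds for an arc in a disc by Schur's lemma, and any two systems which cut $S$ into discs are related by adding and removing arcs \cite{Hat}. The factors in \eqref{cutform} lie in $1+v\Z[[v]]$.

\section{Surfaces with boundary}\label{secboundary}

In this section $S$ has no closed component. Suppose that an $\A$-module with an involution and a symmetric bilinear form has an almost orthonormal basis $B$ of bar invariant elements. Then
\begin{equation}\label{signed}
\pm B=\{x\mid\overline{x}=x\text{ and }\bra x,x\ket\in1+v\Z[[v]]\}.
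\end{equation}
This is the argument of \cite[14.2]{Lus}: the condition on $\bra x,x\ket$ forces the coefficients of $x$ into $\Z[v]$, and bar invariance then makes them integers whose squares sum to $1$. We call such a basis \emph{canonical}.

\begin{theorem}\label{boundary}
The module $\Sk_\A(S)$ has a canonical basis $B(S)$. Orientation preserving diffeomorphisms which respect the labels preserve $\pm B(S)$.
\end{theorem}

\begin{proof}
Choose arcs which cut $S$ into discs. Theorem \ref{KL} c) and \eqref{cut} give an almost orthonormal, bar invariant $\K$-basis of $\Sk(S)$. We call its elements \emph{spin networks}.

We first claim that the coefficients of $x\in\Sk_\A(S)$ in this basis lie in $\F$, and that those belonging to a maximal label of $x$ lie in $\A$. For $u_1,\dots,u_k\in\dot U_\A$, view the action of $u_i$ on $V_{\lambda_i}$ as a tensor in $V_{\lambda_i}\otimes V_{\lambda_i}^*$. Evaluate $x_\lambda$ on these tensors and on vectors from the Weyl lattices at the marked points, and sum over $\lambda$. The result lies in $\A$. Indeed, if an integral net crosses $a_i$ in a lattice $Y_i$, then the result is its value on the tensors in $Y_i\otimes Y_i^*$ given by the $u_i$.

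Now take $u_i=u_i'1_{\lambda_i}u_i''$. These elements act by zero on $V_\kappa$ unless $\kappa\geq\lambda_i$, and the tensors which they define for $\kappa=\lambda_i$ span $\Delta_{\lambda_i}\otimes\Delta_{\lambda_i^*}$. This proves the claim about maximal labels. The other claim follows by descending induction on $\lambda$, because $\Delta_\kappa^*$ and $\Delta_{\kappa^*}$ have the same $\F$-span.

Next let $e$ be a spin network with label $\lambda$. By Theorem \ref{KL} b) and Proposition \ref{tilting}, its functionals extend to the tensor products in which $\Delta_{\lambda_i}$ and $\Delta_{\lambda_i^*}$ are replaced by $X_{\lambda_i}$ and $X_{\lambda_i}^*$. This gives an integral net $x_e$ such that all labels of $x_e-e$ are smaller than $\lambda$. By the first step, any such family $(x_e)$ is an $\A$-basis of $\Sk_\A(S)$.

We correct the $x_e$, by induction on $\lambda$, to bar invariant elements
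\[
b_e\in e+\sum_{e'}v\Z[[v]]\,e',
\]
where $e'$ runs over the finitely many spin networks with smaller labels. We have $x_e-\overline{x_e}=\sum r_{e'}b_{e'}$ with $r_{e'}\in\A$ and $\overline{r_{e'}}=-r_{e'}$. Write $r_{e'}=s_{e'}-\overline{s_{e'}}$ and subtract $\sum s_{e'}b_{e'}$ to make $x_e$ bar invariant. Every element of $\F$ is the sum of a bar invariant element of $\A$ and an element of $v\Z[[v]]$. We therefore reach $b_e$ by subtracting bar invariant multiples of the $b_{e'}$ in descending order. The last assertion of the theorem follows from \eqref{signed}.
\end{proof}

\begin{lemma}\label{top}
Let $a$ be any system of arcs. Every $b\in B(S)$ has a largest label $\lambda$ on $a$, and its other components have coefficients in $v\Z[[v]]$. The map $b\mapsto b_\lambda$ is a bijection from $\pm B(S)$ onto the disjoint union of the sets $\pm B(S_a;\lambda)$.
\end{lemma}

\begin{proof}
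Extend $a$ to a system which cuts $S$ into discs, and write $b=\pm b_e$. The first statement is then clear. The element $b_e$ is an $\A$-linear combination of the nets $x_{e'}$ with labels at most $\lambda$ on $a$, and the $\lambda$-components of these nets are integral. So $b_\lambda$ is integral, bar invariant and congruent to $\pm e$. Now use \eqref{signed}.
\end{proof}

For $x\in\Sk(S)$ we put $\val(x)=\frac12\val\bra x,x\ket$. This is the least valuation of a coefficient of $x$ in any almost orthonormal basis. The \emph{completion} $\widehat{\Sk}(S)$ consists of all sums $\sum_br_bb$ with $r_b\in\F$ and $\val(r_b)\to\infty$. One may equally use spin networks in this definition.

\section{The Plancherel formula at $q=0$}\label{secannulus}

In this section we describe the canonical basis of the annulus. Put one marked point on each boundary circle, with labels $\nu$ and $\nu'^*$. Cutting along a radial arc identifies the skein space with
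\[
\T(\nu,\nu')=\bigoplus_{\lambda\in\weights^+}\Hom_\C(V_\lambda\otimes V_\nu,V_{\nu'}\otimes V_\lambda).
\]
We call $\lambda$ the \emph{loop label}, and write $B(\nu,\nu')$ for the canonical basis. Gluing annuli makes these spaces the morphism spaces of a $*$-category, the tube category. For $f\in\T(\nu,\nu)$, let $\tau(f)$ be the quantum trace of the component with loop label $0$. This is a trace, and \eqref{cutform} gives
\begin{equation}\label{tubeform}
\bra f,g\ket=k_{\nu'}\,\tau(f^*g),\qquad k_{\nu'}=\frac{\bra\cap_{\nu'},\cap_{\nu'}\ket}{d_{\nu'}}\in q^{(2\rho,\nu')}(1+v\Z[[v]])
\end{equation}
for $f,g\in\T(\nu,\nu')$.

Let $T$ be the compact torus with characters $t^\epsilon$, $\epsilon\in\weights$. Given $f:V_\lambda\otimes V_\nu\to V_{\nu'}\otimes V_\lambda$, choose a basis $(\xi_j)$ of $V_\lambda$ of vectors of weights $\epsilon_j$, with dual basis $(\xi^j)$. Define $\pi_\mu(f)(t):V_\nu[\mu]\to V_{\nu'}[\mu]$ by
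\[
\pi_\mu(f)(t)\,\zeta=\sum_jt^{\epsilon_j}(\id\otimes\xi^j)f(\xi_j\otimes\zeta).
\]
Then $\pi_\mu(\cdot)(t)$ is a $*$-representation of the tube category.

For real $q$, the tube category is Morita equivalent to the convolution algebra of $G_q$, see \cite{NY}. A representation of $G_q$ corresponds to the family of its multiplicity spaces for the compact quantum subgroup. By Frobenius reciprocity, the unitary principal series correspond to the $\pi_\mu(\cdot)(t)$. Depending on conventions one has to replace $\mu$ by $-\mu$ or $t$ by $t^{-1}$, which does not affect the following statement.

\begin{theorem}[{\cite[Sections 3 and 5]{VY}}]\label{plancherel}
The representations $\pi_\mu(\cdot)(t)$ are irreducible, and their equivalence classes depend only on the $W$-orbit of $(\mu,t)$. For $f\in\T(\nu,\nu)$ we have
\[
\tau(f)=\frac1{|W|}\sum_{\mu\in\weights}\int_T\tr\pi_\mu(f)(t)\prod_{\alpha>0}\bigl(q^{(\alpha,\mu)}+q^{-(\alpha,\mu)}-t^\alpha-t^{-\alpha}\bigr)\,dt.
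\]
\end{theorem}

In \cite{VY} both sides carry an extra factor $d_\nu$, which on the right comes from the Duflo-Moore operators. Both sides are rational in $v$, so the identity holds over $\K$, with the integral read as the constant term.

From now on $\mu$ is dominant, with stabilizer $W_\mu$. For $f\in\T(\nu,\nu')$ we put
\[
\tilde\pi_\mu(f)=q^{(\rho,\nu'-\mu)}\pi_\mu(f).
\]
We view this as a matrix over $\K[\weights]$, using the canonical bases of $V_\nu$ and $V_{\nu'}$. The valuation of such a matrix is the least valuation of its coefficients. Theorem \ref{plancherel} and \eqref{tubeform} give
\begin{equation}\label{parseval}
\bra f,g\ket=u\sum_{\mu\in\weights^+}\frac1{|W_\mu|}\int_T\tr\bigl(\tilde\pi_\mu(f)^*\tilde\pi_\mu(g)\bigr)\prod_{\alpha>0}|1-q^{(\alpha,\mu)}t^\alpha|^2\,dt
\end{equation}
with $u\in1+v\Z[[v]]$. For $f=g$ the leading coefficients of the nonzero summands are positive. Hence
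\begin{equation}\label{norm}
\val(f)=\min_\mu\val\tilde\pi_\mu(f).
\end{equation}

At $v=0$ only the roots orthogonal to $\mu$ survive in \eqref{parseval}. We are left with the Weyl integration formula for the Levi subgroup with Weyl group $W_\mu$. Let $R_\mu=\Z[\weights]^{W_\mu}$ be the representation ring of this subgroup. We write $\Irr_\mu\subset R_\mu$ for the orthonormal basis of irreducible characters, and $\chi^*$ for the dual of $\chi$.

For a crystal element $s$ put $\varepsilon(s)=\sum_i\varepsilon_i(s)\varpi_i$, where the $\varpi_i$ are the fundamental weights.

\begin{lemma}\label{symbol}
There is a sign $\eta=\pm1$ with the following property. If $\val\tilde\pi_\mu(f)\geq0$, then the matrix $\sigma_\mu(f)$ with entries
\[
\sigma_\mu(f)_{rs}=t^{\eta(\varepsilon(s)-\varepsilon(r))}\,\tilde\pi_\mu(f)_{rs}\big|_{v=0}
\]
is $W_\mu$-invariant. If $f$ is also integral, then these entries lie in $R_\mu$.
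\end{lemma}

\begin{proof}
Let $s_i\in W_\mu$ be a simple reflection, and restrict $f$ to the corresponding Levi subalgebra of semisimple rank one. The simple modules of this subalgebra which contain the weight $\mu$ are the modules $E_m$ of highest weight $\mu+m\alpha_i$, for $m\geq0$. Let $E$ be the simple module of highest weight $m\varpi_i$, and let $\phi_m:E\otimes E_0\to E_m\otimes E$ be a nonzero intertwiner. By a formula of Etingof and Kirillov \cite{EK} in rank one, we can normalize it so that
\[
\varphi_m:=\pi_\mu(\phi_m)=t^{m\varpi_i}\prod_{k=1}^m(1-q_i^{2\eta k}t^{-\alpha_i}).
\]
The sign $\eta$ depends only on the convention for the coproduct. The leading coefficient of $\varphi_m$ at $v=0$ is $\pm t^{\eta m\varpi_i}$ times an $s_i$-invariant monomial.

Let $f'$ be the part of $f$ between summands $E_m\subset V_\nu$ and $E_{m'}\subset V_{\nu'}$. Since $E_0$ is one-dimensional, $\pi_\mu(\phi_{m'}^*f'\phi_m)$ is a linear combination of characters of the subalgebra. So it is $s_i$-invariant, and the same holds for $\pi_\mu(\phi_{m'}^*\phi_{m'})$. Dividing, we see that $\pi_\mu(f')\varphi_m/\varphi_{m'}$ is $s_i$-invariant. By Theorem \ref{KL} a), the summands of type $E_m$ correspond at $v=0$ to the crystal elements of weight $\mu$ with $\varepsilon_i=m$. Taking leading coefficients gives the first claim.

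If $f$ is integral, the coefficients of $\pi_\mu(f)$ map $\Delta_\nu[\mu]$ into $\Delta_{\nu'^*}^*$. So their matrix entries lie in $\F$, which gives the second claim.
\end{proof}

We call $\sigma_\mu(f)$ the \emph{symbol} of $f$. We say that $f$ is \emph{$\mu$-pure} if $\pi_{\mu'}(f)=0$ for all dominant $\mu'\neq\mu$. Matrix units are denoted by $E_{rs}$.

The braiding and the inverse braiding $V_\kappa\otimes V_\nu\to V_\nu\otimes V_\kappa$ define two elements $z_\kappa^\pm\in\T(\nu,\nu)$ with loop label $\kappa$. By triangularity of the $R$-matrix they act by scalars, and we name them so that
\begin{equation}\label{wilson}
\pi_\mu(z_\kappa^\pm)=\sum_\epsilon\dim V_\kappa[\epsilon]\,q^{\pm(\epsilon,\mu)}t^\epsilon.
\end{equation}

\begin{lemma}\label{pure}
Let $\chi\in\Irr_\mu$, and let $r,s$ be crystal elements of weight $\mu$ for $V_{\nu'}$ and $V_\nu$. Then $\chi E_{rs}$ occurs with nonzero coefficient in the symbol of some $\mu$-pure $f\in\T(\nu,\nu')$ with $\val(f)\geq0$.
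\end{lemma}

\begin{proof}
Let $\mathcal{Z}$ be the algebra generated by the $z_\kappa^\pm$. At $v=0$, the function $q^{(\kappa,\mu)}\pi_\mu(z_\kappa^-)$ becomes the character in $\Irr_\mu$ with highest weight $\kappa$, and $q^{(\kappa,\mu)}\pi_\mu(z_{\kappa^*}^+)$ becomes its dual. These characters generate $R_\mu$. So every element of $\Q R_\mu$ is the value at $v=0$ of an element of $\pi_\mu(\mathcal{Z})$.

Let $\mathbf{T}$ be the algebraic torus over $\K$ with character group $\weights$. By \eqref{wilson}, the restriction of $\pi_\mu$ to $\mathcal{Z}$ is evaluation along the finite map $t\mapsto(q^\mu t,q^{-\mu}t)$ into $\mathbf{T}/W\times\mathbf{T}/W$. The images of these maps are irreducible of equal dimension. If those for $\mu$ and $\mu'$ agree, then there are $w,w'\in W$ with $w(q^\mu t)\,w'(q^\mu t^{-1})=q^{2\mu'}$ for all $t$. This forces $w=w'$ and $\mu'=\mu$. Hence some $z\in\mathcal{Z}$ is $\mu$-pure with $\pi_\mu(z)\neq0$.

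Let $m$ be the number of entries of our matrices. By irreducibility and the existence of $z$, there are $\mu$-pure elements $f_1,\dots,f_m$ of nonnegative valuation such that the $\tilde\pi_\mu(f_j)$ are linearly independent over $\K[\weights]$. Choose them so that the determinant of these $m$ vectors has least possible valuation. Then their symbols are linearly independent over $\Q R_\mu$. Otherwise we could lift a relation involving $f_1$, say, to elements $z_j\in\mathcal{Z}$, and lower the valuation by replacing $f_1$ with $v^{-1}\sum f_jz_j$.

Thus the symbols of $\mu$-pure elements form a $\Q R_\mu$-module of full rank. This module contains $\theta R_\mu E_{rs}$ for some nonzero $\theta\in R_\mu$. The coefficient of $\chi$ in $\theta\theta^*\chi$ is $\|\theta\chi\|^2>0$.
\end{proof}

\begin{theorem}\label{crystal}
For every $b\in B(\nu,\nu')$ there is exactly one $\mu\in\weights^+$ with $\sigma_\mu(b)\neq0$. The map $b\mapsto(\mu,\sigma_\mu(b))$ is a bijection from $\pm B(\nu,\nu')$ onto the set of pairs $(\mu,\pm\chi E_{rs})$, where $\chi\in\Irr_\mu$ and $r,s$ are crystal elements of weight $\mu$.
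\end{theorem}

\begin{proof}
By \eqref{norm} and Lemma \ref{symbol}, the family $(\sigma_\mu(b))_\mu$ is an integer linear combination of the orthonormal vectors $\chi E_{rs}$. By \eqref{parseval}, these families are orthonormal as $b$ varies. So each of them equals some $\pm\chi E_{rs}$, and the map is injective. It is surjective by Lemma \ref{pure}.
\end{proof}

We call $\mu$ the \emph{flux} of $b$. The crystal of $V_\mu$ has a single element of weight $\mu$, which we denote by $0$. For $\chi\in\Irr_\mu$, we write $b_\chi\in\pm B(\mu,\mu)$ for the element of flux $\mu$ with symbol $\chi$. Note that
\begin{equation}\label{mult}
\tilde\pi_\mu(gh)=\tilde\pi_\mu(g)\tilde\pi_\mu(h)\qquad\text{for }h\in\T(\nu,\mu),\ g\in\T(\mu,\nu').
\end{equation}

Gluing along a circle amounts to gluing along an arc and then filling a hole. Both steps preserve the $\F$-span of the integral nets. By \eqref{norm}, composition therefore extends continuously to the completions $\widehat\T(\nu,\nu')$.

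\begin{lemma}\label{idempotents}
There are self-adjoint central idempotents $p_\mu\in\widehat\T(\nu,\nu)$ with sum $1$ such that $\pi_{\mu'}(p_\mu)=\delta_{\mu\mu'}$. Each $p_\mu$ is a finite sum of products $gh$ with $h\in\widehat\T(\nu,\mu)$ and $g\in\widehat\T(\mu,\nu)$.
\end{lemma}

\begin{proof}
By \eqref{norm}, the map $\bigoplus_\mu\tilde\pi_\mu$ embeds $\widehat\T(\nu,\nu)$ isometrically into the direct sum of the closures of the images of the $\tilde\pi_\mu$. By Lemma \ref{symbol} and Theorem \ref{crystal}, the leading coefficient of any element of this direct sum is attained. Successive approximation shows that the embedding is onto, and this gives the $p_\mu$.

Let $g_r\in\pm B(\mu,\nu)$ and $h_r\in\pm B(\nu,\mu)$ have flux $\mu$ and symbols $E_{r0}$ and $E_{0r}$. By \eqref{mult} we have $\tilde\pi_\mu(\sum_rg_rh_r)\equiv1$. Hence $p_\mu\sum_rg_rh_r$ is invertible in $p_\mu\widehat\T(\nu,\nu)$.
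\end{proof}

\section{Pairs of pants}\label{secpants}

In this section we transfer the preceding results to other surfaces. Let $S$ be connected with at least two boundary circles, each carrying one marked point. Single out a circle $c$, and write $\Sk(S;\nu)$ to indicate its label. Attaching an annulus along $c$ defines a right action of the tube category.

Choose an arc, with both ends on another boundary circle, which cuts off an annulus containing $c$ and no other marked point. Then
\[
\Sk(S;\nu)=\bigoplus_\kappa\Sk(S';\kappa)\otimes\T(\nu,\kappa),
\]
where $S'$ is the rest of the surface. Write $x=\sum b'\otimes f_{b'}$, with $b'$ running over the canonical bases of $S'$. We define $\pi_\mu(x)$, $\tilde\pi_\mu(x)$ and $\sigma_\mu(x)$ by stacking the corresponding matrices of the $f_{b'}$ in a column.

By Lemma \ref{top}, the canonical basis of $S$ is congruent, up to signs, to the basis of all products $b'\otimes b$. Therefore \eqref{norm}, \eqref{mult}, Lemma \ref{pure} and Theorem \ref{crystal} hold for $S$ as well, with a larger set of rows $r$. In particular, every $x\in B(S;\nu)$ has a flux $\mu\leq\nu$ at $c$. The tube action extends continuously to the completions, the adjoint of $f$ is $f^*$, and $xp_\mu\equiv x$.

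So far the flux only describes $x$ at $v=0$. The next result gives exact statements.

\begin{prop}\label{cells}
Let $x\in B(S;\nu)$ have flux $\mu$.
\begin{enumerate}[a)]
\item We have $\pi_{\mu'}(x)=0$ unless $\mu'\leq\mu$.
\item For $y\in\Sk(S;\mu)$ and $f\in\T(\nu,\mu)$, the product $yf$ is a linear combination of canonical elements of flux at most $\mu$. If $y$ and $f$ are canonical, then the coefficients of the elements of flux $\mu$ are integers, namely the coefficients of $\sigma_\mu(y)\sigma_\mu(f)$.
\item There are canonical elements $y$ and $f$ as in b) such that $x=\pm yf$ modulo canonical elements of smaller flux.
\end{enumerate}
\end{prop}

\begin{proof}
a) A Dehn twist along $c$ acts by the element $D\in\T(\nu,\nu)$ given by the identity map of $V_\nu\otimes V_\nu$, and $\pi_{\mu'}(D)=t^{\mu'}$. By Theorem \ref{boundary}, $xD^m$ is canonical up to sign for every $m\geq0$. Let $\lambda_m$ be its largest loop label.

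By Lemma \ref{pure} there is a $\mu$-pure $y$ with $\val(y)\geq0$ in which $x$ has a coefficient of valuation zero. The element $y_m=q^{m(\mu,\mu)}yz_{m\mu}^-$ is $\mu$-pure with symbol $t^{m\mu}\sigma_\mu(y)$. So $\val(y_m)\geq0$, and $xD^m$ has a coefficient of valuation zero in $y_m$. The spin network congruent to $\pm xD^m$ must then occur in $y_m$. It follows that $\lambda_m\leq m\mu+\lambda$ for one of the finitely many loop labels $\lambda$ of $y$.

If $t^\epsilon$ occurs in $\pi_{\mu'}(x)$, then $t^{m\mu'+\epsilon}$ occurs in $\pi_{\mu'}(xD^m)$. By the definition of $\pi_{\mu'}$ this gives $m\mu'+\epsilon\leq\lambda_m\leq m\mu+\lambda$. Letting $m\to\infty$, we see that $\mu-\mu'$ is a nonnegative combination of simple roots. It lies in the root lattice because $\mu$ and $\mu'$ are weights of $V_\nu$.

b) Let $\mu'$ be maximal among the fluxes which occur in $yf$. By a) and the linear independence of the symbols, $\pi_{\mu'}(yf)\neq0$. So $\mu'$ is a weight of $V_\mu$, which proves the first claim.

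Now let $y$ and $f$ be canonical. Glue them along an arc, lift the result to an integral element by Lemma \ref{top}, and fill the hole. We obtain an integral element which differs from $yf$ by products with a middle label smaller than $\mu$. By the first claim, the coefficients of flux $\mu$ in $yf$ therefore lie in $\A$. They are bar invariant. Applying $\tilde\pi_\mu$ and using a) and \eqref{mult}, we see that they are regular at $v=0$, with the stated values there. Hence they are constant.

c) If $\sigma_\mu(x)=\pm\chi E_{rs}$, take $y$ and $f$ with symbols $\pm\chi E_{r0}$ and $\pm E_{0s}$.
\end{proof}

From now on $\Pi$ is a pair of pants, and labels are triples of weights.

\begin{lemma}\label{decay}
Let $x\in\Sk(\Pi;\nu)$ and $y\in\Sk(\Pi;\nu')$. As the $f_i$ run over the spin networks in $\T(\nu_i,\nu_i')$, we have $\val\bra x,y(f_1\otimes f_2\otimes f_3)\ket\to\infty$.
\end{lemma}

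\begin{proof}
This is an Euler characteristic count, as in \cite{BFK}. We take $v$ real. Write $r\lesssim s$ if $r=O(v^{-C}s)$ as $v\to0$, where the exponent $C$ does not depend on the $f_i$. Let $\lambda_i$ be the loop label of $f_i$. If $X$ is a fixed object, then every simple summand of $V_\lambda\otimes X$ has quantum dimension $\gtrsim d_\lambda$. Since $f_i^*f_i$, formed in $\C$, has quantum trace $\lesssim d_{\lambda_i}$, the operator norm of $f_i$ is $\lesssim1$.

Cut $\Pi$ along three seams into two hexagons. We may assume that on a given seam $x$ has a fixed simple label $X$, and $y$ a fixed label $Y$. This seam is also crossed by the loops of two of the $f_i$. With suitable orientations, the total label is $V_{\lambda_i}^*\otimes Y\otimes V_{\lambda_j}$. By \eqref{cutform}, the scalar product is a finite sum over isometries of $X$ into this object, one for each seam. Each summand is a fixed factor times a product of two closed diagrams, one for each hexagon. In particular, the scalar product vanishes unless the $\lambda_i$ are within a bounded distance of each other. In that case put $d=d_{\lambda_1}$.

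Turn each isometry into a morphism $\phi:V_{\lambda_i}\otimes X\to Y\otimes V_{\lambda_j}$. Then $\phi^*\phi$ has quantum trace $\lesssim1$, so $\|\phi\|\lesssim d^{-1/2}$. In the diagram of a hexagon, the strands with labels $\lambda_i$ join to form a single loop. This loop passes through three morphisms of the type $\phi$ and through some of the $f_i$, and the rest of the diagram is fixed. The value of the diagram is therefore the quantum trace of an endomorphism of $V_{\lambda_1}$ of norm $\lesssim d^{-3/2}$. So each hexagon contributes $\lesssim d^{-1/2}$, and the scalar product is $\lesssim d^{-1}$. Since $\val(d_\lambda^{-1})\to\infty$, the claim follows.
\end{proof}

Call an element of $B(\Pi;\mu)$ \emph{taut} if its flux at the $i$-th circle is $\mu_i$ for each $i$. By Proposition \ref{cells}, the elements of smaller flux at the $i$-th circle span the same space as the nets which factor through a smaller label near that circle. This space is stable under all three algebras $\T(\mu_j,\mu_j)$.

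Let $N(\mu)$ be the $\Z$-span of the taut elements, with these elements as an orthonormal basis. For $y\in N(\mu)$ and $\chi\in\Irr_{\mu_i}$, let $y\chi$ be the taut part of $yb_\chi$. By Proposition \ref{cells} b), this makes $N(\mu)$ a module over $R=R_{\mu_1}\otimes R_{\mu_2}\otimes R_{\mu_3}$. We write $\Irr$ for the basis of $R$ formed by products of irreducible characters.

\begin{prop}\label{free}
There is a set $B_0(\Pi;\mu)$ of taut elements such that every taut element is equal to $\pm s\chi$ for a unique pair $s\in B_0(\Pi;\mu)$, $\chi\in\Irr$, and every $s\chi$ is taut up to sign.
\end{prop}

\begin{proof}
First consider one factor $R_{\mu_i}$ alone. The canonical elements of flux $\mu_i$ at the $i$-th circle have the symbols $\pm\chi E_{r0}$. So they span a direct sum of copies of $R_{\mu_i}$, each with its standard basis. The elements which are not taut span a submodule. This submodule is a sum of some of the copies, because $\chi\chi^*$ contains $1$. Hence the analogue of the proposition holds for each $R_{\mu_i}$. In particular, $\chi^*$ is adjoint to $\chi$.

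Next we show that for taut $x,y$, only finitely many of the integers $\bra x,y\chi\ket$ with $\chi\in\Irr$ are nonzero. Let $p$ be the product of the three idempotents $p_{\mu_i}$. It annihilates canonical elements which are not taut, and fixes taut ones modulo $v$. So $\bra x,y\chi\ket\equiv\bra x,yb_\chi p\ket$, where the first scalar product is taken in $N(\mu)$. By Lemma \ref{decay}, the functional $f\mapsto\bra x,yf\ket$ is the scalar product with an element $g$ of the completed tensor product of the $\widehat\T(\mu_i,\mu_i)$. We can expand $gp=\sum r_\chi b_\chi p$ with $\val(r_\chi)\to\infty$, and the vectors $b_\chi p$ are almost orthonormal. All scalar products $\bra gp,b_\chi p\ket$ have nonnegative valuation. Hence so do all $r_\chi$, and $r_\chi\equiv\bra x,y\chi\ket$. This proves the claim.

We can therefore define
\[
(x|y)=\sum_{\chi\in\Irr}\bra x\chi,y\ket\,\chi\in R.
\]
This form is $R$-linear in $y$, it satisfies $(x|y)^*=(y|x)$, and $(x|x)\neq0$ for taut $x$. Call a taut element $s$ \emph{$i$-primitive} if the $s\chi$ with $\chi\in\Irr_{\mu_i}$ are orthonormal. If $x$ is not $i$-primitive, then $x=\pm x'\chi$ with $x'$ taut and $\chi$ not a unit. In this case $(x|x)=\chi\chi^*(x'|x')$. Since $R$ is a Noetherian domain, this can be repeated only finitely often. So every taut element lies in $sR$ for some $s$ which is $i$-primitive for all $i$.

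For such an $s$, we show by induction on $j$ that the elements $s\chi_1\cdots\chi_j$ with $\chi_i\in\Irr_{\mu_i}$ are orthonormal. It suffices to show that $\bra s\chi_1\cdots\chi_{j-1},s\chi_j\ket=0$ unless all the characters are trivial. Both entries are unit vectors of $N(\mu)$, so they are either orthogonal or equal up to sign. In the second case $\chi_1\cdots\chi_{j-1}\mp\chi_j$ annihilates $s$, and hence $(s|s)$. It is then zero in $R$, and all the characters are trivial.

Thus $sR$ has a basis of taut elements $\pm s\chi$. If two such modules share a taut element, then they coincide, again because $\chi\chi^*$ contains $1$. We choose one $s$ for each of these modules.
\end{proof}

\section{The canonical basis of a closed surface}\label{secmain}

In this section we prove our main result. Let $\Sigma$ be a closed connected oriented surface of genus $g\geq2$. For a finite set $Z\subset\Sigma$, let $\Sigma_Z$ be obtained by removing a small disc around each point of $Z$. Take $|Z|=3g-3$. Given $\lambda\in(\weights^+)^Z$, let $c_\lambda$ be the operator which adds a loop labelled $V_{\lambda_z}$ around each hole $z$. The \emph{Yang-Mills form} is
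\begin{equation}\label{YM}
\bra x,y\ket_\Sigma=\sum_{\lambda}\prod_{z\in Z}d_{\lambda_z}\,\bra x,c_\lambda y\ket,\qquad x,y\in\Sk(\Sigma_Z),
\end{equation}
compare \cite{BFK}. We shall see that this series converges in $\Q((v))$ and depends only on the images of $x$ and $y$ in $\Sk(\Sigma)$. Any two choices of $Z$ are isotopic. So the resulting symmetric form on $\Sk(\Sigma)$ is independent of $Z$, and it is invariant under the mapping class group.

Let $\Gamma$ be a system of $3g-3$ oriented curves which cuts $\Sigma$ into a union $\Sigma'$ of pairs of pants. Each $\gamma\in\Gamma$ gives two boundary circles $\gamma^\pm$ of $\Sigma'$. For $\mu\in(\weights^+)^\Gamma$, label $\gamma^+$ by $\mu_\gamma$ and $\gamma^-$ by $\mu_\gamma^*$. Let $B_0(\mu)$ be the product of the sets from Proposition \ref{free} over all pairs of pants, and put $\Irr_\mu=\prod_\gamma\Irr_{\mu_\gamma}$.

\begin{theorem}\label{main}
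The module $\Sk_\A(\Sigma)$ has an almost orthonormal basis $B(\Sigma)$ of bar invariant elements. We have
\[
\pm B(\Sigma)=\{x\in\Sk_\A(\Sigma)\mid\overline{x}=x\text{ and }\bra x,x\ket_\Sigma\in1+v\Z[[v]]\},
\]
and the mapping class group of $\Sigma$ preserves this set. For every pants decomposition $\Gamma$, the basis is parametrized by the triples $(\mu,s,\chi)$ with $\mu\in(\weights^+)^\Gamma$, $s\in B_0(\mu)$ and $\chi\in\Irr_\mu$.
\end{theorem}

The proof has three steps. We express the Yang-Mills form as a trace, use this to find almost orthonormal vectors in a completion, and finally correct a spanning set of $\Sk_\A(\Sigma)$ towards these vectors.

Choose $Z$ to contain one point of each $\gamma\in\Gamma$. Then $\Gamma$ becomes a system of arcs in $\Sigma_Z$ with cut surface $\Sigma'$. Write $M(\nu,\nu')$ for the skein space of $\Sigma'$ with labels $\nu_\gamma$ at $\gamma^+$ and $\nu_\gamma'^*$ at $\gamma^-$. We now use the symbols $\T(\nu,\nu')$, $p_\mu$, $R_\mu$ and $b_\chi$ for tensor products over $\Gamma$. The tube category acts on $M$ from the right at the circles $\gamma^+$, and from the left at the circles $\gamma^-$. We have $\Sk(\Sigma_Z)=\bigoplus_\nu M(\nu,\nu)$. By the gluing rule for circles, $\Sk(\Sigma)$ is the quotient of this space by the relations
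\begin{equation}\label{balanced}
hw=wh,\qquad w\in M(\nu'',\nu'),\quad h\in\T(\nu',\nu'').
\end{equation}

The results of Section \ref{secpants} apply to the left action too, by rotating the annulus so that its boundary circles are exchanged. This rotation preserves the signed canonical bases and the spans of nets which factor through smaller labels. It therefore takes $p_\mu\in\widehat\T(\mu,\mu)$ to $p_{\mu^*}$, and it identifies $R_\mu$ with $R_{\mu^*}$ together with their signed bases.

\begin{lemma}\label{factorization}
The series \eqref{YM} converges. It extends to a form on $\bigoplus_\nu\widehat M(\nu,\nu)$ which is continuous on each pair of summands and respects the relations \eqref{balanced}, also for completed $w$ and $h$. For $x\in\widehat M(\nu,\nu)$ and $y\in\widehat M(\nu',\nu')$ we have $\bra x,y\ket_\Sigma=\Tr K_{x,y}$, where $K_{x,y}$ is the operator on $\widehat\T(\nu,\nu')$ defined by
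\[
\bra f,K_{x,y}f'\ket=\bra fx,yf'\ket.
\]
\end{lemma}

\begin{proof}
First let $x$ and $y$ be integral. Apply Lemma \ref{decay} to each pair of pants. It shows that $K_{x,y}$ is given by an element of the completed tensor square of $\widehat\T(\nu,\nu')$. So $K_{x,y}$ is a limit of finite rank operators and has a trace. The tube actions are continuous, so $\val(K_{x,y})\geq\val(x)+\val(y)-C$, with $C$ depending only on $\nu$ and $\nu'$. Hence $K_{x,y}$ and its trace extend to the completions.

The net $c_\lambda y$ crosses the arc $\gamma$ with label $V_\lambda^*\otimes V_{\nu'}\otimes V_\lambda$, where we omit the index $\gamma$. For real $v$, choose a maximal family of isometries of $V_\nu$ into this object with orthogonal ranges. Each isometry, together with the half of the loop on one side of $\gamma$, is an element $f\in\T(\nu,\nu')$ with $\tau(f^*f)=d_\nu/d_\lambda$. These elements form an orthogonal basis of the part of $\T(\nu,\nu')$ with loop label $\lambda$. The $\nu$-component of $c_\lambda y$ is $\sum_ff^*yf$. By \eqref{tubeform}, left multiplication by $f^*$ is adjoint to left multiplication by $(k_\nu/k_{\nu'})f$. So \eqref{cutform} gives
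\[
d_\lambda\bra x,c_\lambda y\ket=\frac{d_\lambda}{k_{\nu'}d_\nu}\sum_f\bra fx,yf\ket=\sum_f\frac{\bra fx,yf\ket}{\bra f,f\ket}.
\]
Summing over $\lambda$, we see that \eqref{YM} converges to $\Tr K_{x,y}$.

Finally, let $w$ and $h$ be as in \eqref{balanced}. Define $K:\widehat\T(\nu,\nu'')\to\widehat\T(\nu,\nu')$ by $\bra f,Kf'\ket=\bra fx,wf'\ket$. This is again a limit of finite rank operators. We have $K_{x,hw}=hK$ and $K_{x,wh}=Kh$, so the two traces agree.
\end{proof}

Write $x\sim y$ if $x-y$ lies in the radical of this form. Propositions \ref{cells} and \ref{free} show that the taut elements of $M(\mu,\mu)$ are, up to signs, the elements $\psi s\chi$ with $s\in B_0(\mu)$ and $\psi,\chi\in\Irr_\mu$. For a triple $\beta=(\mu,s,\chi)$ we put
\[
|\beta|=\mu,\qquad e_\beta=p_\mu(s\chi)p_\mu\in\widehat M(\mu,\mu).
\]

\begin{lemma}\label{expansion}
The vectors $e_\beta$ are almost orthonormal for the Yang-Mills form. For $x\in\widehat M(\nu,\nu)$ and $\mu\leq\nu$ we have $xp_\mu\sim\sum_{|\beta|=\mu}r_\beta e_\beta$, with $r_\beta\in\F$ and $\val(r_\beta)\to\infty$.
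\end{lemma}

\begin{proof}
Let $\beta=(\mu,s,\chi)$ and $\beta'=(\mu',s',\chi')$. Since the idempotents are central, the operator $K=K_{e_\beta,e_{\beta'}}$ satisfies $K=p_\mu Kp_{\mu'}$. So its trace vanishes if $\mu\neq\mu'$.

If $\mu=\mu'$, we compute the trace in the almost orthonormal basis $b_\psi p_\mu$ of $p_\mu\widehat\T(\mu,\mu)$. The matrix coefficient of $K$ at $(\psi,\psi')$ is congruent to the integer $\bra\psi s\chi,s'\chi'\psi'\ket$, computed in the span of the taut elements. Hence
\[
\bra e_\beta,e_{\beta'}\ket_\Sigma\equiv\sum_{\psi\in\Irr_\mu}\bra\psi s\chi,s'\chi'\psi\ket=\delta_{ss'}\delta_{\chi\chi'}.
\]
Here only $\psi=1$ contributes, by Proposition \ref{free}.

For the second claim, write $p_\mu=\sum g_rh_r$ as in Lemma \ref{idempotents}. Then $xp_\mu\sim\sum p_\mu h_rxg_rp_\mu$, and the right hand side lies in $p_\mu\widehat M(\mu,\mu)p_\mu$. By Proposition \ref{cells} a), it is a convergent combination of the vectors $p_\mu(\psi s\chi)p_\mu=p_\mu b_\psi sb_\chi p_\mu$. Each of these is equivalent to $p_\mu sb_\chi b_\psi p_\mu$, which is a finite integer combination of the $e_\beta$.
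\end{proof}

For $\beta=(\mu,s,\chi)$, let $x_\beta\in\pm B(\Sigma_Z)$ be the element with largest label $\mu$ on $\Gamma$ whose $\mu$-component is $s\chi$, see Lemma \ref{top}. Let $A_{\leq\mu}\subset\Sk_\A(\Sigma)$ be the image of the integral elements of $\Sk(\Sigma_Z)$ whose labels are at most $\mu$. Let $A_{<\mu}$ be the sum of the $A_{\leq\mu'}$ with $\mu'<\mu$.

\begin{lemma}\label{span}
The images of the $x_\beta$ with $|\beta|\leq\mu$ span $A_{\leq\mu}$ over $\A$.
\end{lemma}

\begin{proof}
By Lemma \ref{top}, every integral $w\in M(\mu,\mu)$ is the $\mu$-component of an integral element with labels at most $\mu$. The class $\Phi(w)\in A_{\leq\mu}/A_{<\mu}$ of this element depends only on $w$. The map $\Phi$ is linear and surjective.

Let $c$ be one of the circles $\gamma^\pm$, say $\gamma^+$. Let $y$ and $f$ be canonical elements which can be composed at $c$, with middle label $\kappa\leq\mu_\gamma$, to give $yf\in M(\mu,\mu)$. Let $z$ be the point of $Z$ on $\gamma$. Draw a parallel copy $\gamma'$ of $\gamma$ on the side of $c$, and remove a further disc around a point $z'\in\gamma'$. Cutting along $\Gamma$ and $\gamma'$ now produces $\Sigma'$ and an annulus. Lemma \ref{top} gives an integral element $u$ on $\Sigma_{Z\cup\{z'\}}$ whose component of largest label is $y\otimes f$.

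We compute the image of $u$ in $\Sk_\A(\Sigma)$ in two ways. If we first fill in $z'$, we get an integral element with labels at most $\mu$. By Proposition \ref{cells} b), its $\mu$-component $w$ equals $yf$ modulo canonical elements of flux smaller than $\kappa$ at $c$. If we first fill in $z$ and move $\gamma'$ to $\gamma$, we get an integral element whose labels are at most $\mu$, and at most $\kappa$ on $\gamma$.

If $\kappa<\mu_\gamma$, it follows that $\Phi(w)=0$. By Proposition \ref{cells} c) and induction on the flux at $c$, the map $\Phi$ vanishes on all canonical elements which are not taut.

If $\kappa=\mu_\gamma$, then the second computation gives an element whose $\mu$-component equals $fy$ modulo elements which are not taut. Taking $f=b_\psi$, we obtain $\Phi(y\psi)=\Phi(\psi y)$ for taut $y$. Hence $\Phi(\psi s\chi)=\Phi(s\chi\psi)$, and the image of $\Phi$ is spanned by the $\Phi(s\chi)$. Induction on $\mu$ finishes the proof.
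\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $|\beta|=\mu$. Decompose each component of $x_\beta$ by means of the idempotents $p_{\mu'}$. Lemma \ref{expansion} gives
\[
x_\beta\sim e_\beta+\sum_{|\beta'|<\mu}r_{\beta'}e_{\beta'},\qquad r_{\beta'}\in\F,\quad\val(r_{\beta'})\to\infty.
\]
By induction on $\mu$, we construct bar invariant elements $b_\beta\in x_\beta+\sum_{|\beta'|<\mu}\A x_{\beta'}$ which have such an expansion with all $r_{\beta'}\in v\Z[[v]]$.

Start with $x_\beta$, which is bar invariant. Suppose that the least valuation of the $r_{\beta'}$ is $-m\leq0$. It is attained for finitely many $\beta'$. For each of these, subtract the appropriate integer multiple of $(v^m+v^{-m})b_{\beta'}$, or of $b_{\beta'}$ if $m=0$. This preserves bar invariance and increases the least valuation. After at most $m+1$ steps we arrive at $b_\beta$.

The $b_\beta$ are almost orthonormal because the $e_\beta$ are. In particular, their images in $\Sk_\A(\Sigma)$ are linearly independent. Every integral net can be moved off $Z$, so these images span $\Sk_\A(\Sigma)$ by Lemma \ref{span}. The description of $\pm B(\Sigma)$ is \eqref{signed}. Mapping classes preserve $\Sk_\A(\Sigma)$, the bar involution and the Yang-Mills form, and hence they preserve $\pm B(\Sigma)$.
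\end{proof}

\section{Further remarks on the main result}\label{secremarks}

In this section we explain the geometric meaning of the parameters in Theorem \ref{main}, and compare the basis with the classical one.

The proof shows that $A_{\leq\mu}$ is spanned by the $b_\beta$ with $|\beta|\leq\mu$. So if $\beta=(\mu,s,\chi)$, then $\mu_\gamma$ is the least weight $\kappa$ such that $b_\beta$ is a combination of nets which cross $\gamma$ in a single edge with label at most $\kappa$. This description does not involve the other curves of $\Gamma$. Thus every basis element has a well-defined intersection number in $\weights^+$ with every essential oriented simple closed curve.

The Dehn twist along $\gamma$ acts by the element $D$, and $\pi_{\mu_\gamma}(D)=t^{\mu_\gamma}$. Since it permutes $\pm B(\Sigma)$, comparing leading terms shows that it changes the parameters only by multiplying $\chi_\gamma$ with $t^{\mu_\gamma}$. Taking highest weights identifies the pairs $(\mu_\gamma,\chi_\gamma)$ with $(\weights\times\weights)/W$. For $G=\SL(2,\mathbb{C})$ this is the set $\Z^2/\pm$ of Dehn-Thurston coordinates at $\gamma$.

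\begin{prop}
Take disjoint, essential, pairwise non-isotopic simple closed curves on $\Sigma$, and label each of them by a simple module. The resulting net lies in $\pm B(\Sigma)$.
\end{prop}

\begin{proof}
The net is integral and bar invariant. Extend the curves to a pants decomposition. For $\mu=0$ we have $p_\mu=1$ in $\T(0,0)$, and $b_\chi$ is a system of loops labelled by simple modules. The empty net on a pair of pants is $i$-primitive for all $i$ by \eqref{cutform}. So it belongs to $B_0(\Pi;0)$ up to sign, since $\Irr_0$ contains no unit other than $1$. Our net is therefore one of the $\pm e_\beta$. The claim follows from Lemma \ref{expansion} and Theorem \ref{main}.
\end{proof}

For $G=\SL(2,\mathbb{C})$ these nets span the skein algebra \cite{Prz}. In this case $B(\Sigma)$ is therefore the band basis of \cite{Thu}, up to signs.

\section{Character varieties}\label{seccharacter}

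In this section we specialize Theorem \ref{main} to $v=1$. We view $\Hom(\pi_1\Sigma,G)$ as an affine scheme. Setting $v=1$ in an integral net gives a net labelled by representations of $G$. Contracting this net with holonomies gives a $G$-invariant regular function on $\Hom(\pi_1\Sigma,G)$.

\begin{theorem}
This construction defines an isomorphism
\[
\Sk_\A(\Sigma)\otimes_\A\mathbb{C}\cong\mathbb{C}[\Hom(\pi_1\Sigma,G)]^G,
\]
where $v$ acts on $\mathbb{C}$ by $1$. In particular, the ring of regular functions on the $G$-character variety of $\Sigma$ has a basis on which the mapping class group acts by signed permutations.
\end{theorem}

\begin{proof}
First consider a surface $\Sigma_Z$ with $Z$ nonempty. In the proof of Theorem \ref{boundary} we attached to each $x\in\Sk_\A(\Sigma_Z)$ a multilinear $\A$-valued form on $\dot U_\A$. The function associated with $x$ is determined by the value of this form at $v=1$, so specialization is well-defined. The bases in Theorem \ref{KL} c) specialize to bases of the classical invariants. By triangularity and the Peter-Weyl theorem, $\Sk_\A(\Sigma_Z)\otimes_\A\mathbb{C}$ is therefore the skein space of $\Sigma_Z$ for the category of representations of $G$.

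Let $A'$ be the $\A$-module generated by the integral nets on $\Sigma$, modulo isotopy and all relations which hold in some $\Sk_\A(\Sigma_Z)$ with $Z$ nonempty. The proof of Lemma \ref{span} uses only these relations. So the elements $b_\beta$ span $A'$. They are linearly independent in the quotient $\Sk_\A(\Sigma)$, and hence $A'=\Sk_\A(\Sigma)$.

Every net and every local relation avoids some point of $\Sigma$. By the first paragraph, $A'\otimes_\A\mathbb{C}$ is therefore the skein space of $\Sigma$ for the category of representations of $G$. This skein space is $\mathbb{C}[\Hom(\pi_1\Sigma,G)]^G$, see \cite{BBJ}, \cite{Coo}. All the identifications commute with the mapping class group.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AGS} A.~Yu.~Alekseev, H.~Grosse and V.~Schomerus, \emph{Combinatorial quantization of the Hamiltonian Chern-Simons theory I}, Comm. Math. Phys. 172 (1995).

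\bibitem{BBJ} D.~Ben-Zvi, A.~Brochier and D.~Jordan, \emph{Quantum character varieties and braided module categories}, Selecta Math. 24 (2018).

\bibitem{BNR} E.~Buffenoir, K.~Noui and Ph.~Roche, \emph{Hamiltonian quantization of Chern-Simons theory with $SL(2,\mathbb{C})$ group}, Classical Quantum Gravity 19 (2002).

\bibitem{BR} E.~Buffenoir and Ph.~Roche, \emph{Harmonic analysis on the quantum Lorentz group}, Comm. Math. Phys. 207 (1999).

\bibitem{BFK} D.~Bullock, C.~Frohman and J.~Kania-Bartoszy\'nska, \emph{The Yang-Mills measure in the Kauffman bracket skein module}, Comment. Math. Helv. 78 (2003).

\bibitem{Coo} J.~Cooke, \emph{Excision of skein categories and factorisation homology}, Adv. Math. 414 (2023).

\bibitem{DM} B.~Davison and T.~Mandel, \emph{Strong positivity for quantum theta bases of quantum cluster algebras}, Invent. Math. 226 (2021).

\bibitem{Dot} S.~Doty, \emph{Presenting generalized $q$-Schur algebras}, Represent. Theory 7 (2003).

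\bibitem{EK} P.~Etingof and A.~Kirillov, Jr., \emph{Macdonald's polynomials and representations of quantum groups}, Math. Res. Lett. 1 (1994).

\bibitem{FG} V.~Fock and A.~Goncharov, \emph{Moduli spaces of local systems and higher Teichm\"uller theory}, Publ. Math. IH\'ES 103 (2006).

\bibitem{GT} D.~Gaiotto and J.~Teschner, \emph{Schur quantization and complex Chern-Simons theory}, arXiv:2406.09171.

\bibitem{GS} A.~Goncharov and L.~Shen, \emph{Quantum geometry of moduli spaces of local systems and representation theory}, arXiv:1904.10491.

\bibitem{GHKK} M.~Gross, P.~Hacking, S.~Keel and M.~Kontsevich, \emph{Canonical bases for cluster algebras}, J. Amer. Math. Soc. 31 (2018).

\bibitem{GP} J.~Guilhot and J.~Parkinson, \emph{Balanced representations, the asymptotic Plancherel formula, and Lusztig's conjectures for $\tilde C_2$}, Algebr. Comb. 2 (2019).

\bibitem{Hat} A.~Hatcher, \emph{On triangulations of surfaces}, Topology Appl. 40 (1991).

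\bibitem{Kas} M.~Kashiwara, \emph{On crystal bases of the $q$-analogue of universal enveloping algebras}, Duke Math. J. 63 (1991).

\bibitem{Kir} A.~Kirillov, Jr., \emph{String-net model of Turaev-Viro invariants}, arXiv:1106.6033.

\bibitem{Kup} G.~Kuperberg, \emph{Spiders for rank $2$ Lie algebras}, Comm. Math. Phys. 180 (1996).

\bibitem{LusCells} G.~Lusztig, \emph{Cells in affine Weyl groups II}, J. Algebra 109 (1987).

\bibitem{Lus} G.~Lusztig, \emph{Introduction to quantum groups}, Progress in Mathematics 110, Birkh\"auser, 1993.

\bibitem{NY} S.~Neshveyev and M.~Yamashita, \emph{A few remarks on the tube algebra of a monoidal category}, Proc. Edinb. Math. Soc. 61 (2018).

\bibitem{Prz} J.~H.~Przytycki, \emph{Fundamentals of Kauffman bracket skein modules}, Kobe J. Math. 16 (1999).

\bibitem{Rou} R.~Rouquier, \emph{$q$-Schur algebras and complex reflection groups}, Mosc. Math. J. 8 (2008).

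\bibitem{SW} A.~S.~Sikora and B.~W.~Westbury, \emph{Confluence theory for graphs}, Algebr. Geom. Topol. 7 (2007).

\bibitem{Thu} D.~P.~Thurston, \emph{Positive basis for surface skein algebras}, Proc. Natl. Acad. Sci. USA 111 (2014).

\bibitem{VY} C.~Voigt and R.~Yuncken, \emph{The Plancherel formula for complex semisimple quantum groups}, Ann. Sci. \'Ec. Norm. Sup\'er. 56 (2023).

\end{thebibliography}

\end{document}
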